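\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{stm}{}[section]
\newenvironment{theorem}{\begin{stm}{\bf Theorem.}}{\end{stm}}
\newenvironment{proposition}{\begin{stm}{\bf Proposition.}}{\end{stm}}
\newenvironment{corollary}{\begin{stm}{\bf Corollary.}}{\end{stm}}
\newenvironment{lemma}{\begin{stm}{\bf Lemma.}}{\end{stm}}
\newenvironment{definition}{\begin{stm}{\bf Definition.}\rm}{\end{stm}}
\newenvironment{example}{\begin{stm}{\bf Example.}\rm}{\end{stm}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sG}{\mathcal{G}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\divi}{div}

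\title{Fano varieties with small minimal log discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a log Fano pair with lc singularities. We prove that every point $x\in X$ lies on a rational curve $C$ with $-(K_X+\Delta)\cdot C\leq \mld_x(X,\Delta)+1$. If the pair is klt, the inequality can be made strict unless $(X,\Delta)$ is a cone with vertex $x$.

The second statement rests on a characterisation of cones with no hypothesis on the canonical class: a normal projective variety covered by the rational curves of minimal degree through one point is a cone with this point as vertex.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\Delta)$ be a log Fano pair of dimension $n\geq 2$, i.e.\ $X$ is a normal complex projective variety, $\Delta$ is an effective $\Q$-divisor and $-(K_X+\Delta)$ is $\Q$-Cartier and ample. The degree of a curve $C\subset X$ is
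$$
\deg C:=-(K_X+\Delta)\cdot C .
$$
The goal of this paper is to determine how the singularity at a point bounds the degree of the rational curves through it. For manifolds the answer is due to Mori and to Cho, Miyaoka and Shepherd-Barron:

\begin{theorem} \cite{Mor79, CMSB02} \label{thmmori}
Let $X$ be a Fano manifold. Every point of $X$ lies on a rational curve of degree at most $n+1$, and on one of smaller degree unless $X\cong\PP^n$.
\end{theorem}

At the other end of the scale are the singularities that are not klt. Extending work of Beltrametti--Sommese \cite{BS87} and Ishii \cite{Ish91}, Beltrametti, H\"oring and Novelli showed that they impose a much stronger restriction:

\begin{theorem} \cite{BHN15} \label{thmbhn}
Let $X$ be a normal projective variety with $-K_X\simeq kH$, where $k$ is a positive integer and $H$ is an ample Cartier divisor. If $\Nklt(X)\neq\emptyset$, then $k\leq \dim\Nklt(X)+1$. In the case of equality $X$ is a generalised cone with vertex $\Nklt(X)$.
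\end{theorem}

Projective space is a cone with any of its points as vertex, so both theorems give a bound that is attained only by cones. We show that the same is true for all the singularities in between. The invariant that interpolates is the minimal log discrepancy at a closed point. It equals $n$ at a smooth point outside $\Delta$, and it equals $\dim W$ at a general point of an lc centre $W$ of an lc pair.

\begin{theorem} \label{thmbound}
Let $(X,\Delta)$ be an lc log Fano pair. Then every point $x\in X$ lies on a rational curve $C$ such that
$$
\deg C\leq \mld_x(X,\Delta)+1 .
$$
\end{theorem}

\begin{theorem} \label{thmequality}
Let $(X,\Delta)$ be a klt log Fano pair, let $x\in X$ and set $a:=\mld_x(X,\Delta)$. The following are equivalent:
\begin{enumerate}
\item every rational curve through $x$ has degree at least $a+1$;
\item $(X,\Delta)$ is the cone, with vertex $x$, over a klt pair $(B,\Delta_B)$ polarised by an ample Cartier divisor $L$ such that $-(K_B+\Delta_B)\sim_\Q aL$.
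\end{enumerate}
\end{theorem}

The klt hypothesis cannot be dropped (Example \ref{exlc}). The two theorems say precisely how mild the singularities of a Fano variety of large index, or large pseudoindex, have to be:

\begin{corollary} \label{corindex}
Let $(X,\Delta)$ be an lc log Fano pair all of whose rational curves have degree at least $k$. Then every prime divisor $E$ over $X$, with log discrepancy $a(E)$ and centre $c_X(E)$, satisfies
$$
a(E)+\dim c_X(E)\geq k-1 .
$$
If the pair is klt and the set $\{x\in X \mid \mld_x(X,\Delta)=k-1\}$ is not empty, then this set is a linear space and $X$ is a generalised cone having it as vertex.
\end{corollary}

For $a(E)=0$ this is the inequality of Theorem \ref{thmbhn} for lc varieties. We say nothing about singularities that are worse than lc.

The proof of Theorem \ref{thmequality} has two parts. First one shows that the curves of degree $a+1$ through $x$ cover $X$. The second part is purely geometric and holds for arbitrary normal singularities:

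\begin{theorem} \label{thmcone}
Let $X$ be a normal projective variety of positive dimension, $H$ an ample $\Q$-Cartier $\Q$-divisor and $x\in X$ a point. Suppose that
\begin{itemize}
\item[$(*)$] every rational curve $C$ through $x$ satisfies $H\cdot C\geq 1$, and those with $H\cdot C=1$ cover a dense subset of $X$.
\end{itemize}
Then $X$ is a cone with vertex $x$, and $H\equiv \sO_X(1)$.
\end{theorem}

Let us compare these statements with what is known. The bound $n+1$ for singular varieties is due to Jovinelly, Lehmann and Riedl \cite{JLR25}, and the characterisation of $\PP^n$ has been extended to singular varieties in \cite{CT05, FJLR26}. Landi \cite{Lan26} has proved that minimal log discrepancies are lower semicontinuous, hence at most $n$. Thus Theorem \ref{thmbound} improves the bound $n+1$ at every point where $\mld_x\neq n$. If $-(K_X+\Delta)\sim_\Q kH$ with $H$ Cartier, the numerical consequence $k\leq\mld_x+1$ can also be obtained by applying Landi's theorem to the affine cone, whose vertex has minimal log discrepancy $k$. That argument produces no rational curve and does not describe the boundary case. Our proofs do not use \cite{Lan26}.

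For Theorem \ref{thmbound} we replace the complete curves of bend-and-break by holomorphic discs in the affine cone over $X$. Requiring a disc to pass through $x$ along a divisor of log discrepancy $a$ costs $a$ conditions, and one further condition makes a rational curve bubble off. The drop in dimension then bounds the degree of the bubble. The count is inspired by the description of discrepancies through arc spaces \cite{EMY03}, by the finite-dimensional models of arc spaces \cite{GK00, Dri02}, and by the degenerations in \cite{JLR25}. To start it we need the recent theorem of Xu \cite{Xu26} on free curves in the smooth locus. The proof of Theorem \ref{thmcone} studies the foliation generated by the curves through $x$, in the spirit of \cite{ADK08, Hor14}. The comparison of degrees in Lemma \ref{lemterminal} is modelled on an argument of Miyaoka presented in \cite{Keb02}.

\begin{center}
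{\bf Notation}
\end{center}

We work over $\C$ and use the terminology of \cite{KM98, Kol96}. Points are closed points. We write $a(E)$ for the log discrepancy of a prime divisor $E$ over $(X,\Delta)$, and $\mld_x(X,\Delta)$ for the minimum of $a(E)$ over the divisors with centre $x$. A terminal modification of $X$ is a projective birational morphism $X_0\to X$ such that $X_0$ is $\Q$-factorial and terminal and $K_{X_0}$ is nef over $X$. It is obtained from any resolution by a relative MMP \cite{BCHM10}.

\begin{definition}
Let $B$ be a normal projective variety with an ample Cartier divisor $L$, and set $S(B,L)=\bigoplus_{m\geq 0}H^0(B,mL)$. The {\em cone} over $(B,L)$ is $C(B,L)=\Proj S(B,L)[z]$, where $\deg z=1$. It is obtained from $q\colon U=\PP(\sO_B\oplus L)\to B$ by contracting the section $\sigma$ with normal bundle $-L$ to the {\em vertex}. The images of the $q$-fibres are the {\em rulings}. The cone over a pair $(B,\Delta_B)$ carries the image of $q^*\Delta_B$.

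A {\em generalised cone} with vertex $\PP^d$ is a variety $\Proj S[z_0,\dots,z_d]$, where $\deg z_i=1$ and $S=S(B,L)$ or $S=\C$.
\end{definition}

The line bundle $\sO(1)$ of a cone pulls back to $\sigma+q^*L$. Hence the rulings are the only curves of $\sO(1)$-degree one through the vertex.

Besides standard results we use the following two recent theorems.

\begin{theorem} \cite[Thm.1.1]{Xu26} \label{thmxu}
The smooth locus of a klt Fano variety contains a free rational curve.
\end{theorem}

\begin{theorem} \cite{JLR25} \label{thmlength}
Let $X$ be a projective klt variety, and let $F$ be a positive-dimensional irreducible component of a fibre of the contraction of a $K_X$-negative extremal ray. Then $F$ is covered by rational curves $C$ with $-K_X\cdot C\leq\dim F+1$.
\end{theorem}

Rational curves specialise to unions of rational curves. So, given an ample $\Q$-divisor, the locus covered by the rational curves of degree at most (or less than) a given number is closed. We use this without further comment.

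\section{Degenerations of discs} \label{secdiscs}

Let $X\subset\PP^N$ be a normal projective variety of dimension $n$, with hyperplane class $A$ and affine cone $\hat X\subset\C^{N+1}$. We denote by $D$ and $D'$ open discs centred at $0\in\C$, with coordinates $t$ and $s$. The disc $D'$ is shrunk whenever necessary. For a map $\Gamma$ defined on $D\times D'$ we set $\gamma_s=\Gamma(\cdot,s)$.

\begin{lemma} \label{lembubble}
Let $\mu\colon Y\to X$ be a projective birational morphism, possibly the identity. Let $\Gamma\colon D\times D'\to\hat X$ be a holomorphic map vanishing exactly at the origin, and let $e\geq 1$ be the order of $\gamma_0$ at $t=0$. Suppose that $\gamma_0(D\setminus 0)$ lies over the locus where $\mu$ is an isomorphism, and denote by $\bar\gamma_s\colon D\to Y$ the induced maps. Then there is an effective $1$-cycle $Z$ on $Y$, with rational components and connected support, such that:
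\begin{enumerate}
\item $\mu^*A\cdot Z=e$;
\item $\Supp Z$ contains $\bar\gamma_0(0)$ and $\lim_{s\to 0}\bar\gamma_s(0)$;
\item if $G$ is a Cartier divisor whose support is disjoint from $\bar\gamma_0(D\setminus 0)$, and $D_1\Subset D$ is a disc centred at $0$, then for small $s\neq 0$
$$
\deg (\bar\gamma_s^*G)|_{D_1}=\deg\bar\gamma_0^*G+G\cdot Z .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The meromorphic map $D\times D'\dashrightarrow Y$ is holomorphic outside the origin. Blowing up points over the origin we obtain a holomorphic map $g$ to $Y$. Let $Z$ be the push-forward by $g$ of the exceptional part of the fibre over $s=0$. Statement (3) expresses that the intersection number of $g^*G$ with a fibre, computed over $D_1$, does not depend on $s$. Apply it to a general hyperplane, after shrinking $D$, and compare with Rouch\'e's theorem: this gives (1). In particular $Z\neq 0$, so $\Supp Z$ is the image of the exceptional curve. This curve is connected and meets the strict transforms of both axes, whence (2).
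\end{proof}

For the rest of this section and the next one, $(X,\Delta)$ is an lc log Fano pair and $\mu\colon Y\to X$ is a projective log resolution. We write
$$
K_Y+\Delta_Y=\mu^*(K_X+\Delta),\qquad \Delta_Y=\sum_{i\geq 0}(1-a_i)E_i ,
$$
where $E=\sum E_i$ is the snc divisor formed by the exceptional locus and the strict transform of $\Delta$. We assume that $\mu(E_0)$ is a point $x$, and set $a:=a_0$.

\begin{lemma} \label{lemtail}
There is a free rational curve $T\subset Y$ which is disjoint from every $E_i$ with $a_i>1$.
\end{lemma}

\begin{proof}
Run a $K_Y$-MMP over $X$, ending with a terminal modification $X_0$. By the negativity lemma the push-forward of $\Delta_Y$ to $X_0$ is effective. Thus every $E_i$ with $a_i>1$ has been contracted, and $K_{X_0}$ is not pseudoeffective. A further MMP ends with a Mori fibre space $X'$ whose general fibre is a terminal Fano variety. By Theorem \ref{thmxu} the smooth locus of this fibre contains a free rational curve, which is also free in $X'$. The map $X'\dashrightarrow Y$ is an open immersion outside a subset of codimension at least two, and a general deformation of the curve avoids this subset \cite[II.3.7]{Kol96}.
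\end{proof}

Choose coordinates such that $z_0(x)\neq 0$ and $z_0,\dots,z_n$ have no common zero on $X$, and let $p\colon\C^{N+1}\to\C^{n+1}$ be the corresponding projection. Let $R$ be the ramification divisor of $Y\to\PP^n$, so
\begin{equation} \label{eqram}
R\simeq K_Y+(n+1)\mu^*A .
\end{equation}
The manifold $\hat Y=Y\times_X(\hat X\setminus 0)$ is a $\C^*$-bundle over $Y$, and we use the same letter for a divisor on $Y$ and for its pull-back to $\hat Y$. The natural map $\varphi\colon\hat Y\to\C^{n+1}$ has ramification divisor $R$.

Since $p|_{\hat X}$ is generically \'etale, there are forms $F=(F_1,\dots,F_{N-n})$ in the ideal of $X$ such that $J=\det(\partial F_i/\partial z_j)_{j>n}$ is not identically zero on $\hat X$. Near a point of $\hat X$ where $J\neq 0$, the set $\{F=0\}$ coincides with $\hat X$ and $p|_{\hat X}$ is \'etale. Write $\mu$ as the blow-up of an ideal $I_0$. We fix a form $h$, not identically zero on $X$, which is divisible by $J$, vanishes on the zero set of $I_0$, and satisfies
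\begin{equation} \label{eqh}
\deg h\geq n+1,\qquad \mu^*\divi(h)\geq R+E .
\end{equation}

\begin{definition}
A {\em disc} is a holomorphic map $\gamma\colon D\to\hat X$ with $h\circ\gamma\not\equiv 0$. It induces a holomorphic map $\bar\gamma\colon D\to Y$. The disc is {\em good} if $\gamma$ has no zero, $\bar\gamma(0)\in E_0$, and for every $i$ with $a_i>1$ the divisor $\bar\gamma^*E_i$ is zero if $i\neq 0$ and is the reduced point $0$ if $i=0$.

A {\em wedge} is a holomorphic map $\Gamma\colon D\times D'\to\hat X$ such that every $\gamma_s$ is a disc, $\gamma_s$ is good for $s\neq 0$, and $\gamma_0(0)=0$. Its {\em order} is $\ord_{t=0}(h\circ\gamma_0)$.
\end{definition}

These notions are preserved by shrinking $D$. A good disc satisfies
\begin{equation} \label{eqgood}
\deg\bar\gamma^*\Delta_Y\geq 1-a .
\end{equation}

\begin{lemma} \label{lemwedge}
Wedges exist.
\end{lemma}

\begin{proof}
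We use the smoothing of combs, as in \cite[II.7.9]{Kol96}. Let $f_0\colon C\hookrightarrow Y$ be a general complete intersection curve and let $0\in C$ be a point of $C\cap E_0$. The intersection is transversal and lies on no other $E_i$. Let $M$ be the scheme of morphisms $f\colon C\to Y$ with $f(0)=f_0(0)$. Set $\chi=\chi(C,f_0^*T_Y(-0))$ and fix a positive integer $m>\dim_{[f_0]}M-\chi$.

At general points $c_1,\dots,c_m\in C$ attach free deformations $T_1,\dots,T_m$ of the curve $T$ from Lemma \ref{lemtail}. The source of the resulting map is the central fibre of the family over $\C^m$ obtained by blowing up $C\times\C^m$ along the subvarieties $\{c_j\}\times\{\tau_j=0\}$. Consider the relative scheme of morphisms from this family to $Y$ which send $0$ to $f_0(0)$. At the comb it has dimension at least $m+\chi-mK_Y\cdot T$ by \cite[II.1.7]{Kol96}. Since the teeth are free, its fibre over $0\in\C^m$ has dimension at most $\dim_{[f_0]}M-mK_Y\cdot T$. Hence the comb has a one-parameter deformation in which the teeth indexed by some non-empty set $P$ are smoothed. Discarding the other teeth, we see that the cycle
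$$
\mathrm{graph}(f_0)+\sum_{j\in P}\{c_j\}\times T_j
$$
on $C\times Y$ is a limit of graphs of elements of $M$.

Now let all the $c_j$ tend to $0$. By compactness of the Chow variety there is a cycle $\mathrm{graph}(f_0)+\{0\}\times T'$, with $T'\equiv lT$ and $l\geq 1$, in the closure of the set of these graphs. The graphs of a given degree form a constructible set, so this cycle is the limit of a holomorphic family $f_s\in M$, $s\in D'\setminus 0$.

Take a small disc $D\subset C$ around $0$. The map $(t,s)\mapsto\mu(f_s(t))$ is given by holomorphic functions $\Gamma$ without common factor, and $\Gamma(0,0)=0$ because $\mu^*A\cdot T'>0$. If $a_i>1$, then $E_i\cdot T'=0$, so $f_s^*E_i$ and $f_0^*E_i$ have the same degree on $D$. As $f_s(0)\in E_0$, the discs $\gamma_s$ with $s\neq 0$ are good.
\end{proof}

We now place a wedge in a finite-dimensional space of discs. Let $\Gamma$ be a wedge of order $o$. Shrinking $D$, we assume that $\Gamma$ is holomorphic near $\bar D\times D'$ and that $0$ is the only zero of $h\circ\gamma_0$ in $\bar D$. Let $\sB$ be the Banach algebra of continuous functions on $\bar D$ which are holomorphic on $D$, and let $V\subset\sB^{n+1}$ be the space of polynomial maps of degree at most $o$. Let $Q$ be the set of pairs $(s,\gamma)\in D'\times\sB^{N+1}$, close to $(0,\gamma_0)$, such that
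$$
\gamma(\bar D)\subset\hat X \qquad\text{and}\qquad v:=p\circ\gamma-p\circ\gamma_s\in V .
$$
For such a pair, $h\circ\gamma$ has exactly $o$ zeros in $\bar D$, counted with multiplicity, and all are close to $0$.

\begin{lemma} \label{lemmodel}
\begin{enumerate}
\item The map $(s,\gamma)\mapsto(s,v)$ identifies $Q$ with an analytic subset of a neighbourhood of $0$ in $\C\times V$, and $\gamma$ depends holomorphically on $(s,v)$.
\item The function $\deg\bar\gamma^*R$ and the locus of good discs are analytically constructible on $Q$.
\item At a good point $(s,\gamma)$, the locus of good discs has dimension at least $\dim V-\deg\bar\gamma^*R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a square matrix which is holomorphic near $\bar D$ and whose determinant has $\rho$ zeros in $D$ and none on $\partial D$. It acts injectively on vectors with entries in $\sB$, with closed image of codimension $\rho$. We use this twice.

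(1) For $\gamma$ close to $\gamma_0$ the condition $\gamma(\bar D)\subset\hat X$ is equivalent to $F\circ\gamma=0$, by the identity theorem applied near a point where $J\circ\gamma_0\neq 0$. Thus $Q$ is the zero set of
$$
D'\times V\times\sB^{N-n}\to\sB^{N-n},\qquad (s,v,u)\mapsto F(p\circ\gamma_s+v,\,u).
$$
At the base point the derivative in $u$ is a matrix with determinant $J\circ\gamma_0$. Project onto its image and apply the implicit function theorem. This expresses $u$ as a holomorphic function of $(s,v)$, and finitely many equations remain.

(2) Let $I$ be an ideal sheaf on $X$ with zero set in $\{h=0\}$, generated by forms $g_j$ of the same degree $d$. The common zeros of the $g_j\circ\gamma$ form a subspace of $Q\times D$ which is finite over $Q$. The degree of its fibres and their multiplicity at $t=0$ are therefore constructible functions. The same holds for the zero divisor $\divi(\gamma)$ of $\gamma$. If $I\sO_Y=\sO_Y(-G)$, the fibre is the divisor $\bar\gamma^*G+d\divi(\gamma)$, so $\deg\bar\gamma^*G$ and $\mult_0\bar\gamma^*G$ are constructible. Since $I_0\sO_Y$ is $\mu$-ample, every effective divisor on $Y$ supported in $\{h=0\}$ is a difference of two such divisors $G$. This applies to $R$ and to the $E_i$.

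(3) The disc $\gamma$ extends holomorphically across $\partial D$, because $p\circ\gamma$ does and $p|_{\hat X}$ is \'etale along $\gamma(\partial D)$. It has no zero, so it lifts to a map $\hat\gamma$ to $\hat Y$. The graph of $\hat\gamma$ has a Stein neighbourhood \cite{Siu76}. Composing the flows of $n+1$ vertical vector fields which form a frame along the graph, we get a holomorphic map $\Psi(t,u)\in\hat Y$, defined for $t$ near $\bar D$ and $u$ near $0\in\C^{n+1}$. It satisfies $\Psi(t,0)=\hat\gamma(t)$, and each $\Psi(t,\cdot)$ is an open embedding.

For small $u\in\sB^{n+1}$ set $\hat\gamma^u(t)=\Psi(t,u(t))$. With $\rho=\deg\bar\gamma^*R$, the holomorphic map
$$
(s',u)\mapsto\varphi\circ\hat\gamma^u-p\circ\gamma_{s'}\in\sB^{n+1}/V
$$
is Fredholm of index $1+\dim V-\rho$ at $(s,0)$. Its zero set is thus a finite-dimensional analytic germ of at least this dimension. Imposing the single equation $\hat\gamma^u(0)\in E_0$ leaves a germ of dimension at least $\dim V-\rho$, which injects holomorphically into $Q$. Its members are good, since the degrees of the divisors $(\hat\gamma^u)^*E_i$ do not depend on $u$.
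\end{proof}

\section{Proof of Theorem \ref{thmbound}}

We prove a more precise statement, which is also needed for the boundary case. We keep the notation of Section \ref{secdiscs} and set $\eta:=\min\{1,a_0,a_1,\dots\}\geq 0$.

\begin{proposition} \label{propkey}
Let $W\subset Y$ be a countable union of proper closed subvarieties. There is an effective $1$-cycle $Z$ on $Y$ with rational components and connected support, such that $Z$ meets $E_0$, $\mu_*Z\neq 0$, and one of the following holds:
\begin{enumerate}
\item $\deg\mu_*Z\leq a+1-\eta$;
\item $\deg\mu_*Z\leq a+1$, and $Z$ contains a point $y\notin W$ such that $G\cdot Z\geq\mult_{E_0}G$ for every effective divisor $G$ on $Y$ not passing through $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lemwedge} we can choose a wedge $\Gamma$ whose order $o$ is minimal. Let $Q$ be the associated space. Let $Q_1$ be an irreducible component through $(0,\gamma_0)$ of the closure of the good locus, and let $\rho$ be the generic value of $\deg\bar\gamma^*R$ on $Q_1$. Lemma \ref{lemmodel}, applied at a general point of $Q_1$, gives $\dim Q_1\geq\dim V-\rho$.

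On $Q_1$ the point $\gamma(0)$ stays on the line over $x$. Therefore the condition $\gamma(0)=0$ is the single equation $z_0(\gamma(0))=0$, and it is satisfied by $\gamma_0$. Let $Q_2$ be an irreducible component of its zero set in $Q_1$. Then
\begin{equation} \label{eqlower}
\dim Q_2\geq\dim V-\rho-1 .
\end{equation}
Through any point $(s,\gamma)\in Q_2$ there is a germ of a curve in $Q_1$ whose other points are good and have $R$-degree $\rho$. This germ is a wedge with central disc $\gamma$. By minimality its order is at least $o$, so $t=0$ is the only zero of $h\circ\gamma$.

{\em Step 1. An upper bound for $\dim Q_2$.} On a dense smooth open subset $Q_2^\circ\subset Q_2$ we have $\gamma=t^e\gamma'$, where $e\geq 1$ is constant and $\gamma'$ has no zero. The indeterminacy locus of $Q_2^\circ\times D\dashrightarrow Y$ has codimension at least two and lies in $Q_2^\circ\times\{0\}$. Shrinking $Q_2^\circ$, we can therefore assume that the lifts $\hat\gamma'\colon D\to\hat Y$ form a holomorphic family. The pull-backs of $R$ and $E_i$ to $Q_2^\circ\times D$ are multiples of $Q_2^\circ\times\{0\}$. We denote their multiplicities by $\rho'$ and $w_i$.

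A local equation of $E_i$ thus pulls back to $t^{w_i}$ times a unit. So the derivative of the family in a direction tangent to $Q_2^\circ$ is a section of $(\hat\gamma')^*T_{\hat Y}(-\log E)$. It follows that the derivative of $p\circ\gamma=t^e\,\varphi\circ\hat\gamma'$ belongs to the submodule
$$
\Lambda:=t^e\,d\varphi\big((\hat\gamma')^*T_{\hat Y}(-\log E)\big)_0\subset\sO_{D,0}^{\,n+1},
$$
whose colength is
$$
\lambda=(n+1)e+\rho'+\sum w_i .
$$
By \eqref{eqh} we have $\lambda\leq o$. Set $c=1$ if the evaluation $Q_2^\circ\to Y$, $(s,\gamma)\mapsto\bar\gamma(0)$, is nowhere a submersion, and $c=0$ otherwise. If $c=1$, the derivatives of $\hat\gamma'$ take their value at $t=0$ in a hyperplane, and we replace $\Lambda$ by the corresponding submodule. In both cases $\Lambda$ has colength $\lambda+c\leq o+1$, so it contains $t^{o+1}\sO_{D,0}^{\,n+1}$. Hence the linear map
$$
\C\times V\to\sO_{D,0}^{\,n+1}/\Lambda,\qquad (\dot s,\dot v)\mapsto \dot s\,\partial_s(p\circ\gamma_s)+\dot v
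$$
is surjective. Its kernel contains the tangent space of $Q_2^\circ$, so $\dim Q_2\leq 1+\dim V-\lambda-c$. Together with \eqref{eqlower} this yields
\begin{equation} \label{eqcount}
(n+1)e+\rho'+\sum w_i+c\leq\rho+2 .
\end{equation}

{\em Step 2. The degree of the bubble.} Choose $(s,\gamma)\in Q_2^\circ$ and set $y=\bar\gamma(0)$. If $c=0$ we can arrange that $y\notin W$. Take a wedge in $Q_1$ with central disc $\gamma$ as above, and let $Z$ be the cycle given by Lemma \ref{lembubble}. It contains $y$, meets $E_0$ and satisfies $\mu^*A\cdot Z=e>0$. By part (3) of that lemma, \eqref{eqram} and \eqref{eqgood} we have
$$
\rho=\rho'+K_Y\cdot Z+(n+1)e, \qquad \sum(1-a_i)w_i+\Delta_Y\cdot Z\geq 1-a .
$$
The first relation turns \eqref{eqcount} into $-K_Y\cdot Z\leq 2-c-\sum w_i$. Combining this with the second one we get
$$
\deg\mu_*Z=-(K_Y+\Delta_Y)\cdot Z\leq a+1-c-\sum a_iw_i .
$$
All the $a_i$ are non-negative. If $c=1$ or some $w_i$ is positive, we are in case (1). Otherwise $y\notin W$. If $G$ is effective and $y\notin\Supp G$, shrink $D$ so that $\bar\gamma(D)$ avoids $G$. Then $G\cdot Z$ is the degree of $G$ on a nearby good disc, which is at least $\mult_{E_0}G$. So we are in case (2).
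\end{proof}

\begin{proof}[Proof of Theorem \ref{thmbound}]
Choose $Y$ such that $E_0$ computes $\mld_x(X,\Delta)$ and apply Proposition \ref{propkey}. The set $\mu(\Supp Z)$ is connected, one-dimensional and contains $x$. So some component of $\mu_*Z$ is a rational curve through $x$, and its degree is at most $\deg\mu_*Z\leq a+1$.
\end{proof}

\begin{corollary} \label{corcover}
Let $(X,\Delta)$ be a klt log Fano pair, and let $a=\mld_x(X,\Delta)$. If every rational curve through $x$ has degree at least $a+1$, then those of degree $a+1$ cover $X$.
\end{corollary}

\begin{proof}
Since $\eta>0$, case (1) of Proposition \ref{propkey} is impossible. In case (2) the cycle $\mu_*Z$ is a single rational curve of degree $a+1$ through $x$ and $\mu(y)$. As $W$ is arbitrary, these curves are not contained in a proper closed subset.
\end{proof}

\section{Description of varieties covered by minimal curves through a point}

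In this section $(X,H,x)$ satisfies the hypothesis $(*)$ of Theorem \ref{thmcone}. If $X$ is a curve, it is $\PP^1$ and there is nothing to prove. So we assume $n=\dim X\geq 2$. We denote by $X^\circ$ the open set of points lying on no rational curve of $H$-degree less than one. By hypothesis $x\in X^\circ$.

We start by showing that $X$ is a finite image of a cone.

\begin{lemma} \label{lemfinite}
There are a cone $C(B,L)$ and a finite surjective morphism $\pi\colon C(B,L)\to X$ which sends the vertex to $x$, such that $\pi^*\sO_X(mH)\simeq\sO(m)$ whenever $mH$ is Cartier. If $y\in X$ is general, the rulings through the points of $\pi^{-1}(y)$ define pairwise distinct tangent directions at $y$.
\end{lemma}

\begin{proof}
Consider the normalised space of rational curves of $H$-degree one with a marked point mapping to $x$ \cite[II.2]{Kol96}. It is finite over its image in the Chow variety. It is proper, since in a limit cycle the component through $x$ already has degree one. Let $B$ be a component whose curves cover $X$. Let $q\colon U\to B$ be the universal $\PP^1$-bundle, $\sigma$ the marked section, $\pi_U\colon U\to X$ the evaluation, and $L=-\sigma|_\sigma$.

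A member of $|mH|$ avoiding $x$ defines a subscheme of the affine line bundle $U\setminus\sigma$ which is finite and flat over $B$. Its barycentre is a section $\sigma_\infty$ disjoint from $\sigma$, so $U=\PP(\sO_B\oplus L)$. If $mH$ is Cartier, then $\pi_U^*(mH)\simeq m\sigma_\infty$, because both sides have degree $m$ on the fibres and are trivial on $\sigma$. In particular $L=\sigma_\infty|_{\sigma_\infty}$ is semiample. If $L\cdot B'=0$ for a curve $B'\subset B$, then $(\pi_U^*H)^2\cdot q^{-1}(B')=0$, so $q^{-1}(B')$ is mapped to a curve. This contradicts the finiteness over the Chow variety. Thus $L$ is ample, and the Stein factorisation of $\pi_U$ gives $\pi$.

Near a general point $y$ each sheet of $\pi$ defines a foliation by curves. If two sheets give the same direction at $y$, they give the same foliation. The two rulings then have the same image $l$, and the two points over $y$ give the same branch of $l$. Since $\pi^{-1}(x)$ is finite, $l$ has only one branch at $x$. So the two marked curves coincide. They are general in $B$, so the two rulings coincide, and hence so do the two points over $y$.
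\end{proof}

Our task is to prove that $\delta:=\deg\pi$ is equal to one. On $U\setminus\sigma$ we have $T_{U/B}\simeq\sO_U(\sigma+\sigma_\infty)\simeq\sO(1)$. Hence over $X_{\rm reg}\setminus\{x\}$ the differential of $\pi$ along the rulings is a map
\begin{equation} \label{eqxi}
\xi\colon\sO(1)\to\pi^*T_X .
\end{equation}
The next lemma concerns linear spaces through $x$.

\begin{lemma} \label{lemlinear}
Let $w\geq 1$, and consider morphisms $\psi\colon\PP^w\to X$ with $\psi^*H\equiv\sO(1)$.
\begin{enumerate}
\item If $x\in\psi(\PP^w)$ and $g\in\mathrm{Aut}(\PP^w)$ satisfies $\psi\circ g=\psi$, then $g=\mathrm{id}$.
\item Up to diagonal automorphisms, only finitely many $\psi$ send all the coordinate points to $x$. They can be defined over any algebraically closed field of definition of $(X,H,x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\psi$ is finite, $g$ has finite order $d$. Suppose that $d>1$. We can write $g=\mathrm{diag}(\zeta^{c_0},\dots,\zeta^{c_w})$, where $\zeta$ is a primitive $d$-th root of unity and the integers $0\leq c_i<d$ are not all equal. For a general $u\in\PP^w$ the map $t\mapsto[t^{c_0}u_0:\dots:t^{c_w}u_w]$ is non-constant of degree at most $d-1$. Its composition with $\psi$ factors through $t\mapsto t^d$, so $\psi(u)$ lies on a rational curve of $H$-degree at most $(d-1)/d$. Thus $\psi(\PP^w)$ is disjoint from $X^\circ$, a contradiction.

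(2) Embed $X$ by $mH$ and fix $\hat x\in\hat X\setminus 0$ over $x$. After a diagonal automorphism, $\psi$ is given by a tuple $P$ of forms of degree $m$ with $P(e_i)=\hat x$ for all basis vectors $e_i$. These tuples form a constructible subset of an affine space, and it suffices to show that it is finite.

If not, it contains a family parametrised by a punctured disc, with a pole at $s=0$. Multiplying by a positive power of $s$, we get a holomorphic family $P_s$ with $P_0\neq 0$ and $P_0(e_i)=0$ for all $i$. Restrict to a general line through $e_i$ and apply Lemma \ref{lembubble} with $Y=X$. The cycle $Z$ contains a rational curve through $x$, so $P_0$ vanishes to order at least $m$ at $e_i$. Hence $P_0$ does not involve the $i$-th variable. This holds for every $i$, which is absurd.
\end{proof}

We now treat the case where the canonical class is very negative, first on a good model.

\begin{lemma} \label{lemterminal}
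Suppose that $X$ is $\Q$-factorial and terminal of Picard number one, and that $-K_X\equiv\kappa H$ with $\kappa>n$. Then $X\cong\PP^n$ and $H\equiv\sO(1)$.
\end{lemma}

\begin{proof}
If $n=2$, then $X$ is smooth and the statement is clear. So let $n\geq 3$.

We first construct a curve in $X_{\rm reg}$. Fix a smooth point $x'\in X^\circ$ and a resolution $X^\sharp\to X$ which is an isomorphism over $X_{\rm reg}$. By \cite[II.3.11]{Kol96}, a rational curve in $X^\sharp$ through $x'$ and a very general point is very free. Apply Proposition \ref{propkey} with $\Delta=0$, taking for $E_0$ the exceptional divisor of the blow-up of $x'$. Here $a=n$ and $\eta=1$. Rational curves meeting $X^\circ$ have anticanonical degree at least $\kappa>n$, so we are in case (2). Thus a cycle of rational curves, of anticanonical degree at most $n+1<2\kappa$, passes through $x'$ and through a very general point. Both points must lie on the same component $f\colon\PP^1\to X$. Its lift to $X^\sharp$ is very free, so it has $(-K_{X^\sharp})$-degree at least $n+1$. Since $X$ is terminal and $\Q$-factorial, the lift is disjoint from the exceptional locus and its degree is exactly $n+1$. Hence $f(\PP^1)\subset X_{\rm reg}$ and
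$$
f^*T_X\simeq\sO_{\PP^1}(2)\oplus\sO_{\PP^1}(1)^{\oplus n-1},\qquad N_f\simeq\sO_{\PP^1}(1)^{\oplus n-1}.
$$
Moreover $\deg f^*H=(n+1)/\kappa\geq 1$, as $x'\in X^\circ$.

Replace $f$ by a general deformation. It avoids $x$. Since $H^1(f^*T_X(-2))=0$, it passes through a general point $y$ with a general tangent direction. Let $\Sigma$ be the normalisation of a component of $\PP^1\times_XC(B,L)$, of degree $d\geq 1$ over $\PP^1$. From \eqref{eqxi} we get a non-zero map
$$
\sO(1)|_\Sigma\to N_f|_\Sigma .
$$
The source has degree $d(n+1)/\kappa\geq d$, and the target is a sum of copies of one line bundle of degree $d$. Hence $\kappa=n+1$, and the image is spanned by a constant vector of $H^0(\PP^1,N_f(-1))$. If $d\geq 2$, two of the directions defined by the rulings at $y$ are therefore proportional modulo the tangent direction of $f$. The latter then lies in the plane that they span. This is impossible for a general direction, because $n\geq 3$. So $d=1$ for every $\Sigma$.

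It follows that $\pi$ is \'etale in codimension one. Indeed a component of the branch divisor would be ample, so $f$ would meet it transversally at a general point, and this would give some $\Sigma$ with $d\geq 2$. Thus $C(B,L)$ is klt, with anticanonical class $(n+1)\sO(1)$. By the Kobayashi--Ochiai theorem \cite[Thm.2.5]{AD14} it is $\PP^n$. Now $\pi^{-1}(X_{\rm reg})\to X_{\rm reg}$ is \'etale by purity and has simply connected source, so $\pi$ is Galois. By Lemma \ref{lemlinear}(1) it is an isomorphism.
\end{proof}

\begin{proposition} \label{propnegative}
If $(K_X+nH)\cdot H^{n-1}<0$, then $X\cong\PP^n$ and $H\equiv\sO(1)$.
\end{proposition}

\begin{proof}
Let $X_0\to X$ be a terminal modification, $H_0$ the pull-back of $H$ and $\Phi$ the fibre over $x$. The divisor $K_{X_0}+nH_0$ is not pseudoeffective. By the cone theorem $K_{X_0}+\lambda H_0$ is nef for some $\lambda>n$. Choose an effective $\Theta\sim_\Q H_0$, disjoint from $\Phi$, such that $(X_0,\lambda\Theta)$ is klt. By \cite{BCHM10} the $(K_{X_0}+n\Theta)$-MMP with scaling of $\Theta$ ends with a Mori fibre space $X'$. Denote its models by $(X_i,\Theta_i)$. The ray contracted on $X_i$ is $K_{X_i}$-negative and $(K_{X_i}+\lambda_i\Theta_i)$-trivial, where the $\lambda_i>n$ are non-increasing. Let $\kappa$ be the last of them, and $\Theta'$ the transform of $\Theta$ on $X'$. All the models are $\Q$-factorial and terminal.

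{\em Step 1. The MMP is an isomorphism near $\Phi$.} Suppose that this holds for $X_0\dashrightarrow X_i$. A $K_{X_i}$-negative rational curve $C$ meeting $\Phi$ is not contained in $\Phi$. By the negativity lemma $\Theta_i\cdot C$ is at least the $H$-degree of the strict transform of $C$ in $X$, so
\begin{equation} \label{eqtheta}
\Theta_i\cdot C\geq 1 .
\end{equation}
If $C$ belongs to the contracted ray, we get $-K_{X_i}\cdot C>n$. By Theorem \ref{thmlength}, a non-trivial fibre can therefore meet $\Phi$ only if it is all of $X_i$. This proves the claim, and shows that $X'$ has Picard number one, with $-K_{X'}\equiv\kappa\Theta'$. The ample divisor $\Theta'$ is disjoint from $\Phi$, so $\Phi$ is a point. We identify it with $x$.

{\em Step 2. The triple $(X',\Theta',x)$ satisfies $(*)$.} Set $a=\mld_x(X')$. Let $\alpha\colon Y\to X_0$ and $\beta\colon Y\to X'$ be a common resolution such that the reduced fibre over $x$ is an snc divisor $E_x$. Since $X_0$ is terminal and the MMP is $(K_{X_0}+\kappa\Theta)$-non-positive, the divisor
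$$
K_Y+\kappa\alpha^*\Theta-\beta^*(K_{X'}+\kappa\Theta')
$$
is effective. Near $E_x$ it equals $K_Y-\beta^*K_{X'}$, so it is at least $(a-1)E_x$. Let $l\subset Y$ be the transform of a general ruling. Then $K_Y\cdot l+\kappa\geq(a-1)E_x\cdot l$.

Near a general ruling the map $U\dashrightarrow Y$ is a generically finite morphism, and the preimage of $E_x$ is $\sigma$. The logarithmic ramification formula shows that $(K_Y+E_x)\cdot l$ is at most the degree of $K_U+\sigma$ on a ruling, which is $-1$. Thus
$$
\kappa\geq aE_x\cdot l+1\geq a+1 .
$$
By \eqref{eqtheta} all rational curves through $x$ in $X'$ have anticanonical degree at least $\kappa$. Corollary \ref{corcover} now shows that $\kappa=a+1$ and that those of $\Theta'$-degree one cover $X'$.

{\em Step 3. Conclusion.} By Lemma \ref{lemterminal} we have $X'\cong\PP^n$ and $\Theta'\equiv\sO(1)$. The divisor $\Xi=\beta^*\Theta'-\alpha^*\Theta$ is effective and its support is a union of $\beta$-fibres \cite[Lemma 3.39]{KM98}. Suppose that it contains the fibre over a point $z$. Then $z\neq x$, and the strict transform of the line through $x$ and $z$ has positive intersection with $\Xi$. Its image in $X$ is a rational curve through $x$ of $H$-degree less than one, a contradiction. So $\Xi=0$. The ample divisors $H$ and $\Theta'$ thus have numerically equivalent pull-backs to $Y$, hence $X\cong X'$.
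\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcone}]
We use induction on $n$. Arguing by contradiction, assume that $\delta\geq 2$.

{\em Step 1. The foliation generated by the rulings.} Let $\nu\colon\tilde X\to X$ be the Galois closure of $\pi$, with its $\delta$ maps $p_i\colon\tilde X\to C(B,L)$, and set $H_i=p_i^*\sO(1)$. We have $H_i^{\otimes m}\simeq\nu^*\sO_X(mH)$ if $mH$ is Cartier. Let $\Omega$ be the preimage of $X_{\rm reg}\setminus\{x\}$ in $\tilde X$. On $\Omega$ the map \eqref{eqxi} gives maps $\xi_i\colon H_i\to\nu^*T_X$, any two of which are generically independent by Lemma \ref{lemfinite}.

Let $V_1\subset T_X$ be the saturated subsheaf whose pull-back is generically spanned by the $\xi_i$, and let $V_{j+1}$ be the saturation of $V_j+[V_1,V_j]$. The sequence stabilises at a foliation $\sG$. Let $C\subset X_{\rm reg}$ be a general complete intersection curve of high multiples of $H$. The $\Q$-twisted bundle $V_1|_C\langle-H\rangle$ is nef, since after a finite cover $V_1|_C$ is generically generated by the $H_i$. The bracket induces generically surjective $\sO_X$-linear maps $V_1\otimes V_j\to V_{j+1}/V_j$. By induction on $j$, the bundles
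\begin{equation} \label{eqnef}
V_j|_C\langle-H\rangle\quad\text{and}\quad (V_{j+1}/V_j)|_C\langle-2H\rangle
\end{equation}
are nef for all $j\geq 1$. In particular $\sG|_C$ is ample, so the general leaf of $\sG$ is algebraic \cite{BM16, KST07}.

{\em Step 2. The case $\sG=T_X$.} By \eqref{eqnef} we have $(K_X+nH)\cdot C\leq 0$. If the inequality is strict, then $X\cong\PP^n$ by Proposition \ref{propnegative}. The rulings are then mapped to the lines through $x$, which define only one direction at a general point. This contradicts $\delta\geq 2$.

So equality holds, and $V_1=T_X$ by \eqref{eqnef}. The determinant of any $n$ generically independent $\xi_i$ is a section of a line bundle of degree zero on $\nu^{-1}(C)$. Its divisor of zeros is therefore empty, and these $\xi_i$ form a frame on $\Omega$. Any two of the $\xi_i$ belong to such a frame, so the maps $p_i$ take pairwise distinct values at every point of $\Omega$. Hence the Galois group acts freely on $\Omega$ and $\nu|_\Omega$ is \'etale. Up to renumbering,
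$$
T_\Omega=H_1\oplus\dots\oplus H_n .
$$
We conclude by Bott's construction, as in \cite{Bea00}. Taking the bracket and projecting to $H_i$ defines a partial connection on $H_i$ along $\bigoplus_{j\neq i}H_j$. So $\nu^*\sO_X(mH)\simeq H_1^{\otimes m}\simeq H_2^{\otimes m}$ has partial connections along $\bigoplus_{j\geq 2}H_j$ and along $H_1$. Together they form a holomorphic connection. This is impossible, since this line bundle has positive degree on the complete curve $\nu^{-1}(C)\subset\Omega$.

{\em Step 3. The case $\sG\neq T_X$: the leaves.} Let $k_0\subset\C$ be a countable algebraically closed field over which all our data are defined, and let $y\in X$ be generic over $k_0$. Denote by $u_1,\dots,u_\delta$ its preimages under $\pi$. Let $\phi\colon F\to X$ be the normalisation of the closure of the leaf through $y$.

The rulings are tangent to $\sG$, so the component of $\pi^{-1}(\phi(F))$ through $u_j$ is the union of the rulings over a subvariety $B_j\subset B$. The $\PP^1$-bundle over the normalisation of $B_j$ maps onto $F$, and its marked section is contracted to a point $x_j\in\phi^{-1}(x)$. Thus $(F,\phi^*H,x_j)$ satisfies $(*)$. As $\dim F<n$, the variety $F$ is a cone with vertex $x_j$ for every $j$. A cone has only one ruling through $y$, so the points $x_1,\dots,x_\delta$ are distinct by Lemma \ref{lemfinite}.

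We claim that if a polarised variety $F$ of dimension less than $n$ is a cone with each of the points $x_1,\dots,x_\delta$ as vertex, then there is an injective morphism $\iota\colon\PP^w\to F$ which pulls the polarisation back to $\sO(1)$, such that the $x_j$ are the images of points spanning $\PP^w$. This is clear if there is only one point or if $F$ is a curve. Otherwise write $F=C(F_1,L_1)$ with vertex $x_1$, and let $b_j\in F_1$ be the projection of $x_j$ for $j\geq 2$. The general rulings from $x_j$ project to rational curves of $L_1$-degree one through $b_j$, which cover $F_1$. Since $L_1$ is Cartier, $(F_1,L_1,b_j)$ satisfies $(*)$, so $F_1$ is a cone with vertex $b_j$. By induction on the dimension we obtain a map $\PP^{w-1}\to F_1$ for the points $b_j$, and the cone over it is the required $\iota$.

The image of $\iota$ depends only on the set $\{x_1,\dots,x_\delta\}$. Indeed it is the smallest subset containing these points which contains, with any point, the rulings joining it to the $x_j$. Moreover $\iota$ is the normalisation of its image. We regard the $x_j$ as points of $\PP^w$ and set $\psi=\phi\circ\iota$. Note that $w\geq 1$.

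{\em Step 4. The case $\sG\neq T_X$: monodromy.} Since $C(B,L)$ is irreducible, there is a field automorphism $\tau\in\mathrm{Aut}(\C/k_0(y))$ with $\tau(u_1)=u_2$. The morphism $\phi$ is defined over $k_0(y)$, and $\tau$ permutes the $x_j$ in the same way as the $u_j$. So $\tau$ preserves the image of $\iota$. Hence the $\tau$-conjugate of the pointed morphism $\psi\colon(\PP^w,x_1)\to X$ is isomorphic to $\psi\colon(\PP^w,x_2)\to X$.

On the other hand we can choose the coordinate points of $\PP^w$ among the $x_j$, starting with $x_1$. By Lemma \ref{lemlinear}(2) the first pointed morphism is isomorphic to one defined over $k_0$, hence to its own conjugate. We obtain $g\in\mathrm{Aut}(\PP^w)$ with $\psi\circ g=\psi$ and $g(x_1)=x_2\neq x_1$. This contradicts Lemma \ref{lemlinear}(1).
\end{proof}

\section{Description of the boundary case}

\begin{proof}[Proof of Theorem \ref{thmequality}]
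If (2) holds, then $-(K_X+\Delta)\sim_\Q(a+1)\sO(1)$ by Example \ref{excone}, which implies (1).

Assume (1). By Corollary \ref{corcover} the divisor $H=-\frac{1}{a+1}(K_X+\Delta)$ satisfies $(*)$. By Theorem \ref{thmcone} we have $X=C(B,L)$ with vertex $x$, and $H\equiv\sO(1)$. It remains to determine $\Delta$.

Let $E_0$ be a divisor computing the minimal log discrepancy. We claim that $E_0=\sigma$. If not, its centre on $U$ is a proper subvariety $B'$ of $\sigma\cong B$. Apply Proposition \ref{propkey} to a log resolution $Y$ dominating $U$, with $W$ the preimage of $\sigma\cup q^{-1}(B')$. We are in case (2), and $\sO(1)\cdot\mu_*Z=1$. For $m\gg 0$ there is a divisor $M\in|mL|$ which contains $B'$ but not the image of $y$. Let $G$ be the pull-back to $Y$ of $m\sigma+q^*M$, a divisor in the class of $\sO(m)$. Then
$$
m=G\cdot Z\geq\mult_{E_0}G\geq m+1 ,
$$
a contradiction.

Thus the pull-back of $K_X+\Delta$ to $U$ is $K_U+(1-a)\sigma+\Delta_U$, where $\Delta_U$ is the strict transform. It has degree $-(a+1)$ on a general ruling, so $\Delta_U$ has degree zero there. Hence $\Delta_U=q^*\Delta_B$ for an effective $\Q$-divisor $\Delta_B$. Since $X\setminus\{x\}\to B$ is a line bundle, $K_B+\Delta_B$ is $\Q$-Cartier and $(B,\Delta_B)$ is klt. Restricting to $\sigma$ we get $K_B+\Delta_B\sim_\Q a\sigma|_\sigma=-aL$.
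\end{proof}

\begin{proof}[Proof of Corollary \ref{corindex}]
A general point $x\in c_X(E)$ satisfies $\mld_x(X,\Delta)\leq a(E)+\dim c_X(E)$ by \cite[\S 2]{Amb99}. So the inequality follows from Theorem \ref{thmbound}.

Suppose that the pair is klt and that $\Sigma_X=\{x \mid \mld_x(X,\Delta)=k-1\}$ contains a point $x$. By Theorem \ref{thmequality} the pair is the cone with vertex $x$ over $(B,\Delta_B)$, where $-(K_B+\Delta_B)\sim_\Q(k-1)L$. At a point of $X\setminus\{x\}$ over $b\in B$ the minimal log discrepancy is $\mld_b(B,\Delta_B)+1$. Hence $\Sigma_X$ is the union of $x$ and the rulings over $\Sigma_B=\{b \mid \mld_b(B,\Delta_B)=k-2\}$. If $\Sigma_B$ is empty we are done. Otherwise it suffices to show that $(B,L)$ is a generalised cone with vertex $\Sigma_B$. For $\dim B\geq 2$ this holds by induction on the dimension. If $B=\PP^1$ and $b\in\Sigma_B$, then
$$
2-\deg\Delta_B=(k-1)\deg L=(2-\mult_b\Delta_B)\deg L .
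$$
So $\deg L=1$ and $\Delta_B$ is supported at $b$. Thus $\Sigma_B$ is $\{b\}$ or $\PP^1$, and the statement holds as well.
\end{proof}

\section{Examples}

The first example shows that Theorem \ref{thmbound} is sharp for every rational value of the minimal log discrepancy between $0$ and $n$. The last two show that the hypotheses in the boundary case are needed.

\begin{example} \label{excone}
Let $(B,\Delta_B)$ be a klt pair with $-(K_B+\Delta_B)\sim_\Q aL$, where $L$ is ample and Cartier and $a\geq 0$. Let $(X,\Delta)$ be the cone. On $U$ we have
$$
K_U+(1-a)\sigma+q^*\Delta_B\sim_\Q-(a+1)(\sigma+q^*L) .
$$
So $-(K_X+\Delta)\sim_\Q(a+1)\sO(1)$, and $\sigma$ has log discrepancy $a$. Since $(U,\sigma+q^*\Delta_B)$ is lc, a divisor $E$ over the vertex has log discrepancy at least $a\mult_E\sigma\geq a$. Thus the minimal log discrepancy at the vertex is $a$, and the minimal degree of a curve is $a+1$. Taking $B=\PP^{n-1}$, $L=\sO(1)$ and a general boundary of degree $n-a$ with small coefficients, we obtain every rational $a\in[0,n]$.
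\end{example}

\begin{example} \label{exlc}
Let $X=\PP^1\times\PP^1$, and let $\Delta$ be the sum of the two fibres through a point $x$. The pair is lc and log Fano, $\mld_x(X,\Delta)=0$, and every curve has degree at least one. However $X$ is not a cone. So Theorem \ref{thmequality} does not extend to lc pairs.
\end{example}

\begin{example}
Let $X=\PP(1,\dots,1,2)$ be the quotient of $\PP^n$ by the involution which changes the sign of one coordinate, and let $x$ be the image of a general point. The images of the lines through this point cover $X$, and $X$ is a finite image of a cone whose vertex is mapped to $x$. Yet $X$ is not a cone with vertex $x$, since a cone with smooth vertex is a projective space. With $H=\sO_X(2)$ the images of the general lines have degree two, whereas the curve joining $x$ to the singular point has degree one. So in Theorem \ref{thmcone} the covering curves must have minimal degree among all the rational curves through $x$.
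\end{example}

\end{document}
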